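\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\pr}{\mathrm{pr}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{add}[theorem]{Addendum}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{\theenumi.}

\begin{document}
\title{On the Lawson--Yau problem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

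\begin{abstract}
We show that every homotopy equivalence between closed negatively curved
$4$-manifolds is induced by a smooth $s$-cobordism. The corresponding statement
is known to be false in every dimension $n\ge 6$. It follows that the two
manifolds become diffeomorphic after multiplication by any closed manifold of
positive dimension. We also show that their unit tangent bundles are
diffeomorphic, that homeomorphisms between them have zero Casson--Sullivan
invariant, and that the total space of a bundle of negatively curved
$4$-manifolds over a simply connected closed manifold is diffeomorphic to the
product. Whether the two $4$-manifolds are themselves diffeomorphic remains open.
\end{abstract}
\maketitle

\section{Negatively curved four-manifolds}
\subsection{The results}
By a \emph{negatively} (\emph{nonpositively}) \emph{curved manifold} we mean a
closed connected smooth manifold, orientable or not, with a Riemannian metric of
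negative (nonpositive) sectional curvature. Such a manifold is aspherical, so its
fundamental group determines its homotopy type. An \emph{$h$-cobordism}
$(W;M,N)$ is a compact cobordism for which the inclusions of $M$ and $N$ are
homotopy equivalences. It is an \emph{$s$-cobordism} if these equivalences are
simple. We say that $W$ \emph{induces} a map $f\colon M\to N$ if $f$ is homotopic
to the inclusion $M\subset W$ followed by a retraction $W\to N$.

\begin{problem}[Lawson--Yau]\label{prob}
Let $f\colon M\to N$ be a homotopy equivalence between negatively curved
$n$-manifolds. Is $f$ homotopic to a diffeomorphism?
\end{problem}

The answer is positive for $n\le 3$; for $n=3$ this follows from geometrization
and Mostow rigidity. It is negative for every $n\ge 6$, by work of Farrell, Jones
and Ontaneda~\cite{FJ89, On, FJO}. See~\cite{FO04} for a survey. To our knowledge
the cases $n=4$ and $n=5$ are open.

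For $n\ge 5$ it is equivalent to ask whether $f$ is induced by a smooth
$s$-cobordism. For $n=4$ this is a weaker question, because smooth $s$-cobordisms
between $4$-manifolds need not be products~\cite{Do}. We answer the weaker
question. We do not settle Problem~\ref{prob} itself.

\begin{remark}\label{rem_known}
When $n=4$, the topological rigidity theorem of Farrell and Jones~\cite{FJ93}
implies that $f$ is induced by a \emph{topological} $s$-cobordism $W$. The
obstruction to smoothing $W$ relative to its boundary lies in
$H^4(W,\partial W;\Z_2)\cong H_1(N;\Z_2)$. So the answer was known when this group
vanishes. Davis~\cite{Da} proved that $M$ and $N$ are stably diffeomorphic if they
are orientable. Without a curvature assumption there are closed aspherical
$4$-manifolds which are homeomorphic but not diffeomorphic~\cite{DHHRS}, and
homotopy equivalent ones which are not homeomorphic have been announced
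in~\cite{OAI}.
\end{remark}

The fundamental group of a negatively curved manifold is word hyperbolic, so the
next theorem covers all negatively curved $4$-manifolds.

\begin{theorem}\label{thm_main}
Let $M$ and $N$ be nonpositively curved $4$-manifolds with word hyperbolic
fundamental groups. Then every homotopy equivalence $f\colon M\to N$ is induced by
a smooth $s$-cobordism.
\end{theorem}

\begin{cor}\label{cor_main}
Let $f\colon M\to N$ be as in Theorem~\ref{thm_main}. Then
\begin{enumerate}
\item $f\times\id_X\colon M\times X\to N\times X$ is homotopic to a diffeomorphism
for every closed connected smooth manifold $X$ of positive dimension;
\item $M\,\#\,r(\Sp^2\times\Sp^2)$ and $N\,\#\,r(\Sp^2\times\Sp^2)$ are
diffeomorphic for some $r\ge 0$;
\item the unit tangent bundles of $M$ and $N$ are diffeomorphic.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor_torus}
Let $N$ be a negatively curved $4$-manifold and let $j\ge 1$. Every nonpositively
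curved manifold which is homotopy equivalent to $N\times\T^j$ is diffeomorphic to
$N\times\T^j$.
\end{cor}

A homeomorphism $h\colon M\to N$ of closed smooth $4$-manifolds has a
\emph{Casson--Sullivan invariant} $\cs(h)\in H^3(M;\Z_2)$. It obstructs smoothing
$h$, even after connected sum with copies of $\Sp^2\times\Sp^2$, and it is often
non-zero; see~\cite{Ga}. Its analogue in dimension six is the invariant which
detects the counterexamples of~\cite{On}.

\begin{add}\label{add_cs}
Let $M$ and $N$ be as in Theorem~\ref{thm_main}. Then $\cs(h)=0$ for every
homeomorphism $h\colon M\to N$.
\end{add}

Our argument works in families. A \emph{nonpositively} (\emph{negatively})
\emph{curved bundle} is a smooth fiber bundle $p\colon E\to B$ over a closed
connected smooth manifold, together with a smooth metric on its vertical tangent
bundle which makes every fiber $M_b=p^{-1}(b)$ a nonpositively (negatively) curved
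manifold. We allow $B$ to be a point, and Theorem~\ref{thm_main} comes from that
case of the following result.

\begin{theorem}\label{thm_bundles}
Let $p\colon E\to B$ be a nonpositively curved bundle with $4$-dimensional fibers,
and let $N$ be a nonpositively curved $4$-manifold with word hyperbolic
fundamental group. Suppose that $q\colon E\to N$ restricts to a homotopy
equivalence on each fiber. Then
$$
(q,p)\times\id\colon E\times\Sp^1\to N\times B\times\Sp^1
$$
is homotopic to a diffeomorphism, and $(q,p)\colon E\to N\times B$ is induced by a
smooth $h$-cobordism.
\end{theorem}

\begin{cor}\label{cor_sc}
Let $M\to E\to B$ be a negatively curved bundle with $\dim M=4$ and $B$ simply
connected. Then $E$ is diffeomorphic to $M\times B$.
\end{cor}

\begin{remark}
The diffeomorphism in Corollary~\ref{cor_sc} is not claimed to preserve fibers.
Farrell and Ontaneda~\cite{FO10} used exotic spheres to construct smoothly
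non-trivial negatively curved bundles over spheres, with fibers of high dimension.
The corollary says that with $4$-dimensional fibers the smooth structure of the
total space cannot detect such a bundle.
\end{remark}

Theorem~\ref{thm_bundles} and Addendum~\ref{add_cs} are proved in
Sections~\ref{sec_proof} and~\ref{sec_lemmas}. We deduce the other statements
first.

\subsection{Proofs}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
Apply Theorem~\ref{thm_bundles} with $B$ a point and $q=f$. The resulting
$h$-cobordism is an $s$-cobordism because $\Wh(\pi_1N)=0$~\cite{FJ93}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
Let $W$ be a smooth $s$-cobordism which induces $f$. By the product formula for
Whitehead torsion, $W\times X$ is an $s$-cobordism. Its dimension is at least
six, so it is a smooth product. This gives the first statement. The second holds
for any two smoothly $h$-cobordant closed $4$-manifolds; see~\cite[\S 3]{KPR}.

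For the third, choose a smooth retraction $\rho\colon W\to N$. The sphere bundle
of $\rho^*TN$ is an $8$-dimensional $h$-cobordism with fundamental group
$\pi_1N$, so it is a smooth product. Its ends are the sphere bundles of $f^*TN$
and $TN$. Finally, $f^*TN\cong TM$ by Lemma~\ref{lem_radial} below.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_torus}]
Let $X$ be nonpositively curved with $\pi_1X=\Gamma\times\Z^j$, where
$\Gamma=\pi_1N$. By the center theorem of Lawson and Yau~\cite{LY} (see
also~\cite[II.7.1]{BH}), the universal cover of $X$ is a Riemannian product
$\tilde M\times\R^j$. The group $\Z^j$ acts trivially on $\tilde M$ and as a
lattice of translations on $\R^j$. The group $\Gamma$ acts by
$$
\gamma(x,t)=(\gamma x,\,t+\tau(\gamma))
$$
for a homomorphism $\tau\colon\Gamma\to\R^j$. The action of $\Gamma$ on $\tilde M$
is proper and cocompact, and it is free because $\Gamma$ has no torsion. So
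$M=\tilde M/\Gamma$ is a nonpositively curved $4$-manifold homotopy equivalent
to $N$. A partition of unity gives a smooth map $u\colon\tilde M\to\R^j$ with
$u(\gamma x)=u(x)+\tau(\gamma)$, and $(x,t)\mapsto(x,t-u(x))$ descends to a
diffeomorphism $X\to M\times\T^j$. Now apply Corollary~\ref{cor_main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_sc}]
We may assume that $\dim B\ge 1$. Since $B$ is simply connected,
\cite[Proposition~1.4]{FG} gives a map $q\colon E\to M$ which is a homotopy
equivalence on each fiber. By Theorem~\ref{thm_bundles} there is a smooth
$h$-cobordism between $E$ and $M\times B$. It has dimension at least six and
$\Wh(\pi_1M)=0$, so it is a product.
\end{proof}

\section{Smoothing homeomorphisms: an overview}

\subsection{Comments}
The proof combines several known ideas.
\begin{enumerate}
\item The exponential map identifies the tangent bundle of a nonpositively curved
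manifold with a bundle of universal covers. Its use for comparing tangent bundles
goes back to Farrell and Hsiang~\cite{FH}. Ferry and Weinberger~\cite{FW} combined
it with bounded topology to show that homotopy equivalences preserve
\emph{topological} tangent bundles. Versions for fiber bundles are
in~\cite{BFJ}.
\item Farrell and Gogolev~\cite[Theorem~1.5]{FG} used the fiberwise spheres at
infinity to trivialize topologically the unit tangent sphere bundle of a fiber
homotopically trivial negatively curved bundle. The map $\beta$ in
Section~\ref{sec_radial} is their fiberwise boundary map. The averaging along
geodesics which follows it is due to Gromov~\cite{Gr} and is also used
in~\cite{FG}.
\item Shrinking a bounded homeomorphism by dilations is the Alexander trick. The
relations between the Casson--Sullivan invariant, smooth $s$-cobordisms and
diffeomorphisms $M\times\R\to N\times\R$ are discussed in~\cite[\S 5]{HJ}.
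\end{enumerate}
What we add is that the boundary map controls the obstruction to \emph{smoothing},
and that in dimension four the Smale conjecture removes this obstruction.

\subsection{Background}\label{sec_background}
We use the following three theorems.

\medskip
\noindent\textbf{Topological rigidity}~\cite{FJ93}.
{\it Let $X$ be a nonpositively curved manifold. Then $\Wh(\pi_1X)=0$. Let
$j\ge 0$ with $\dim X+j\ge 5$, let $Q$ be a compact topological manifold, and let
$\varphi\colon Q\to X\times\DD^j$ be a homotopy equivalence which restricts to a
homeomorphism $\partial Q\to X\times\partial\DD^j$. Then $\varphi$ is homotopic,
relative to the boundary, to a homeomorphism.}

\medskip
\noindent\textbf{The Smale conjecture}~\cite{Ha, Ce}.
{\it The inclusion of $O(4)$ in the group $\Top(\Sp^3)$ of homeomorphisms of
$\Sp^3$ is a weak homotopy equivalence.}

\medskip
\noindent\textbf{Deformation of embeddings}~\cite[Theorem~5.1]{EK}.
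{\it Let $X$ be a topological manifold without boundary and let $U$ be a compact
neighborhood of a compact set $A\subset X$. Every embedding $U\to X$ which is
sufficiently $C^0$ close to the inclusion is joined by a path of embeddings to an
embedding which is the identity on $A$.}

\medskip
We also need smoothing theory. Let $\varphi\colon Y\to Y'$ be a local
homeomorphism of smooth manifolds without boundary, not necessarily compact. It
identifies the tangent microbundle of $Y$ with the pullback of that of $Y'$. The
stable tangent microbundle of $Y$ thus carries two vector bundle structures. We
denote their difference class by
$$
\kappa(\varphi)\in[Y,\Top/O],
$$
and call $\varphi$ \emph{unobstructed} if $\kappa(\varphi)=0$. By construction,
\begin{equation}\label{eq_natural}
\kappa(\varphi|_U)=\kappa(\varphi)|_U,\qquad
\kappa(\id_X\times\varphi)=\pr_Y^*\,\kappa(\varphi)
\end{equation}
for every open set $U\subset Y$ and every smooth manifold $X$. For a
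homeomorphism $h\colon M\to N$ of closed $4$-manifolds we have
$[M,\Top/O]=H^3(M;\Z_2)$ and $\kappa(h)=\cs(h)$; see~\cite[\S 2]{Ga}.

Now let $\dim Y\ge 5$. By~\cite[Essay~IV, Theorems~4.1 and~10.1]{KS}, $\varphi$
is unobstructed if and only if the smooth structure pulled back by $\varphi$ is
concordant to the given one. This has the following consequences.
\begin{enumerate}
\item[(S1)] Local diffeomorphisms are unobstructed. Compositions of unobstructed
maps are unobstructed.
\item[(S2)] If two open embeddings are joined by a path of open embeddings and one
of them is unobstructed, then so is the other.
\item[(S3)] An unobstructed homeomorphism of closed manifolds is isotopic to a
diffeomorphism.
\end{enumerate}
For (S1), pull back a concordance. For (S2), pull back the product structure by
$(y,s)\mapsto(\varphi_s(y),s)$, which is an open embedding by invariance of
domain. Property (S3) is the theorem that concordance implies
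isotopy~\cite[Essay~I, Theorem~4.1]{KS}.

\subsection{Scheme of the proof}
Suppose that $B$ is a point. By topological rigidity, $f\times\id$ is homotopic to
a homeomorphism $H\colon M\times\Sp^1\to N\times\Sp^1$, and we must show that
$\kappa(H)=0$. Lifting $H$ through the exponential maps gives a fiberwise
homeomorphism $G$ of tangent bundles, which has the same obstruction as $H$.

We construct a second fiberwise homeomorphism $K$ from the geometry. On $T_xM$ it
maps each ray to the ray determined by the boundary map of $f$. Its angular part
is a family of homeomorphisms of $\Sp^3$, so $K$ is isotopic to a linear map. Both
$G$ and $K$ stay at bounded distance from the lift of $f\times\id$. Hence
$G\circ K^{-1}$ is bounded, and a dilation conjugates it to a map close to the
identity. So $G$ is unobstructed.

For a general base we cannot dilate in the directions of $B$. Instead we choose $H$
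so that it moves the $B$-coordinate very little.

\section{Proof of Theorem~\ref{thm_bundles}}\label{sec_proof}

\subsection{Reduction to the vanishing of an obstruction}
After a homotopy we may assume that $q$ is smooth. Let $V\to E$ be the vertical
tangent bundle. For $e\in E$ and $x\in N$ the exponential maps
$$
\exp_e\colon V_e\to M_{p(e)},\qquad \exp_x\colon T_xN\to N
$$
are universal coverings. On $V_e$ and on $T_xN$ we write $|\cdot|$ for the
Euclidean norm and $d$ for the distance of the pulled back Riemannian metric.
Lines through the origin are geodesics for $d$, and nonpositive curvature gives
\begin{equation}\label{eq_log}
d(0,u)=|u|,\qquad |u-u'|\le d(u,u').
\end{equation}
Let $q_e\colon V_e\to T_{q(e)}N$ be the lift of $q$ determined by
$$
\exp_{q(e)}\circ\, q_e=q\circ\exp_e,\qquad q_e(0)=0.
$$
These lifts form a smooth map $V\to q^*TN$. A map between bundles over the same
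base is called \emph{fiberwise} if it covers the identity.

\begin{lemma}\label{lem_radial}
There are a constant $C_0$ and a fiberwise homeomorphism $k\colon V\to q^*TN$,
preserving the zero section, such that
\begin{enumerate}
\item $d(k_e(v),q_e(v))\le C_0$ for all $e\in E$ and $v\in V_e$;
\item $k$ is isotopic through fiberwise homeomorphisms to a smooth isomorphism of
vector bundles.
\end{enumerate}
\end{lemma}

Fix a Riemannian metric on $B$ whose injectivity radius is greater than $3$. Write
$\Sp^1=\R/\Z$ and put
$$
Y=E\times\Sp^1,\qquad Z=N\times\Sp^1\times B,\qquad F(e,z)=(q(e),z,p(e)).
$$
Let $\pi\colon Z\to B$ be the projection. We say that $H\colon Y\to Z$ is
\emph{$\delta$-homotopic} to $F$ if there is a homotopy $F_s$ with $F_0=F$,
$F_1=H$ and
$$
d_B(\pi F_s(y),\pi F(y))<\delta\qquad\text{for all } y\in Y,\ s\in[0,1].
$$

\begin{lemma}\label{lem_block}
For every $\delta>0$ there is a homeomorphism $H\colon Y\to Z$ which is
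$\delta$-homotopic to $F$.
\end{lemma}

\begin{prop}\label{prop_unobstructed}
There is $\delta>0$ such that every homeomorphism $H\colon Y\to Z$ which is
$\delta$-homotopic to $F$ is unobstructed.
\end{prop}

We prove the proposition in the rest of this section and the two lemmas in
Section~\ref{sec_lemmas}. First we show how they give the theorem.

\begin{proof}[Proof of Theorem~\ref{thm_bundles}]
By Lemma~\ref{lem_block} and Proposition~\ref{prop_unobstructed}, $F$ is homotopic
to an unobstructed homeomorphism. Since $\dim Y\ge5$, it is homotopic to a
diffeomorphism by (S3).

Put $X=N\times B$. The diffeomorphism lifts to a diffeomorphism
$\Phi\colon E\times\R\to X\times\R$ which is homotopic to $(q,p)\times\id$ and
commutes with the unit translation. In particular it changes the $\R$-coordinate
by a bounded amount. Choose $R$ so that $\Phi(E\times\{0\})$ lies above
$X\times\{-R\}$, and let
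$$
W=\Phi\bigl(E\times(-\infty,0]\bigr)\cap\bigl(X\times[-R,\infty)\bigr).
$$
This is a compact smooth cobordism between $\Phi(E\times\{0\})$ and
$X\times\{-R\}$. It is a deformation retract of
$$
W\cup\bigl(X\times(-\infty,-R]\bigr)=\Phi\bigl(E\times(-\infty,0]\bigr),
$$
so the inclusion $W\subset X\times\R$ is a homotopy equivalence. The inclusions of
the two ends of $W$ in $X\times\R$ are homotopy equivalences as well. Hence $W$ is
an $h$-cobordism. Using the projection to $X$ as a retraction, we see that $W$
induces $(q,p)$.
\end{proof}

\begin{proof}[Proof of Addendum~\ref{add_cs}]
Let $B$ be a point and let $q$ be a smooth map homotopic to $h$. Then
$h\times\id_{\Sp^1}$ is $\delta$-homotopic to $F$ for every $\delta$. By
Proposition~\ref{prop_unobstructed} and~\eqref{eq_natural}, $\pr_M^*\cs(h)=0$.
Restricting to $M\times\{0\}$ gives $\cs(h)=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_unobstructed}: the model map}
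Choose a smooth horizontal distribution on $E$ and a linear connection on $V$.
Given $e\in E$ and $w\in T_{p(e)}B$, let $s\mapsto e_{sw}$, $s\in[0,1]$, be the
horizontal lift starting at $e$ of the geodesic $s\mapsto\exp_{p(e)}(sw)$. This
path determines two maps,
$$
P_{e,w}\colon V_e\to V_{e_w},\qquad
\Lambda_{e,w}\colon T_{q(e_w)}N\to T_{q(e)}N.
$$
The first is parallel transport. The second is the isomorphism of universal
coverings of $N$ which sends $0$ to the endpoint of the lift, starting at $0$, of
the path $s\mapsto q(e_{sw})$. Thus $\Lambda_{e,w}$ is an isometry for $d$, and
\begin{equation}\label{eq_lambda}
\exp_{q(e)}\circ\,\Lambda_{e,w}=\exp_{q(e_w)}.
\end{equation}
Both maps depend continuously on $(e,w)$ and are the identity when $w=0$. Define
maps $V_e\to T_{q(e)}N$ by
$$
q_{e,w}=\Lambda_{e,w}\circ q_{e_w}\circ P_{e,w},\qquad
k_{e,w}=\Lambda_{e,w}\circ k_{e_w}\circ P_{e,w}.
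$$
Each $k_{e,w}$ is a homeomorphism, and Lemma~\ref{lem_radial} gives
\begin{equation}\label{eq_close}
d(k_{e,w}(v),q_{e,w}(v))\le C_0.
\end{equation}

Let $\xi$ and $\zeta$ be the pullbacks to $Y$ of the smooth Euclidean vector
bundles
$$
V\oplus\R\oplus p^*TB\qquad\text{and}\qquad q^*TN\oplus\R\oplus p^*TB,
$$
respectively. We use the same letters for their total spaces. Points of a fiber
over $y=(e,z)$ are written as triples $(\,\cdot\,,t,w)$. Let $\xi_r\subset\xi$ and
$\zeta_r\subset\zeta$ be the open subsets where $|w|<r$. Define fiberwise maps
$\tilde F,K\colon\xi\to\zeta$ by
$$
\tilde F(v,t,w)=(q_{e,w}(v),t,w),\qquad K(v,t,w)=(k_{e,w}(v),t,w).
$$

\begin{claim}\label{claim_K}
The map $K$ is an unobstructed homeomorphism. It preserves the zero section and
maps $\xi_2$ onto $\zeta_2$.
\end{claim}
\begin{proof}
The maps $(v,t,w)\mapsto(k_{e,sw}(v),t,w)$, $s\in[0,1]$, are continuous bijections,
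hence homeomorphisms by invariance of domain. They form an isotopy from
$k\oplus\id\oplus\id$ to $K$. By Lemma~\ref{lem_radial}, the first of these maps is
isotopic to a diffeomorphism. So $K$ is unobstructed by (S1) and (S2). The
remaining statements are clear from the definition.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_unobstructed}: comparison with the model}
We first choose $\delta$. Apply the theorem on deformation of embeddings to the
manifold $\zeta$, taking for $U$ and $A$ the closed disc bundles of radii $1$ and
$1/2$. Together with (S2), it gives $\varepsilon>0$ with the following property.
\begin{enumerate}
\item[$(*)$] Every fiberwise embedding $U\to\zeta$ which moves each point by less
than $2\varepsilon$ is unobstructed on the interior of $A$.
\end{enumerate}
Since $B$ is compact and has injectivity radius greater than $3$, there is
$\delta\in(0,1)$ such that, for $w,w'\in T_bB$ of norm at most $3$,
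\begin{equation}\label{eq_delta}
d_B(\exp_bw,\exp_bw')<\delta\quad\Longrightarrow\quad|w-w'|<\varepsilon .
\end{equation}
Now let $F_s$ be a $\delta$-homotopy from $F$ to a homeomorphism $H$.

Define smooth maps $I\colon\xi_2\to Y\times Y$ and $J\colon\zeta_3\to Y\times Z$ on
the fibers over $y=(e,z)$ by
\begin{align*}
I(v,t,w)&=\bigl(y,\ (\exp_{e_w}(P_{e,w}v),\ z+t)\bigr),\\
J(u,t,w)&=\bigl(y,\ (\exp_{q(e)}u,\ z+t,\ \exp_{p(e)}w)\bigr).
\end{align*}
The map $I$ takes a neighborhood of the zero section diffeomorphically onto a
neighborhood of the diagonal. The map $J$ is a smooth covering of the open set
$$
\Omega=\{(y,x)\in Y\times Z:\ d_B(\pi F(y),\pi(x))<3\}.
$$
By~\eqref{eq_lambda} we have $J\circ\tilde F=(\id\times F)\circ I$ on $\xi_2$. The
homotopy $(\id\times F_s)\circ I$ takes values in $\Omega$ because $\delta<1$. Lift
it through $J$, starting from $\tilde F$. The lift ends at a continuous fiberwise
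map $G\colon\xi_2\to\zeta_3$ with
\begin{equation}\label{eq_G}
J\circ G=(\id\times H)\circ I .
\end{equation}

\begin{claim}\label{claim_G}
The map $G$ is an open embedding.
\end{claim}
\begin{proof}
By invariance of domain it suffices to show that $G$ is injective on the fiber
over each $y=(e,z)$. Let $B_r$ be the open ball of radius $r$ about $p(e)$, and put
$$
Y'=p^{-1}(B_2)\times\Sp^1,\qquad Z'=N\times\Sp^1\times B_3.
$$
Apply the Cartan--Hadamard theorem to each fiber of $p$ over the contractible set
$B_2$. It shows that $I$ makes the fiber of $\xi_2$ over $y$ a universal cover of
$Y'$. Likewise $J$ makes the fiber of $\zeta_3$ over $y$ a universal cover of $Z'$.
By~\eqref{eq_G}, $G$ is a lift of the injective map $H\colon Y'\to Z'$ to these
covers. So two points with the same image under $G$ differ by a deck
transformation in the kernel of $H_*\colon\pi_1Y'\to\pi_1Z'$. This kernel is
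trivial, because $H|_{Y'}$ is homotopic within $Z'$ to the homotopy equivalence
$F\colon Y'\to Z'$.
\end{proof}

Consider the fiberwise open embedding $g=G\circ K^{-1}\colon\zeta_2\to\zeta$. The
homotopy $F_s$ is uniformly continuous. Hence there is $C_1$ such that the
$N$-component and the $\Sp^1$-component of every path $s\mapsto F_s(y)$ lift to
paths of diameter at most $C_1$ in the universal covers. Let
$$
K(v,t,w)=(u,t,w),\qquad G(v,t,w)=g(u,t,w)=(u',t',w').
$$
Then $d(u',q_{e,w}(v))\le C_1$. Using~\eqref{eq_log}, \eqref{eq_close}
and~\eqref{eq_delta}, we get
$$
|u'-u|\le C_0+C_1,\qquad |t'-t|\le C_1,\qquad |w'-w|<\varepsilon .
$$
Choose $\lambda>0$ with $\lambda(C_0+2C_1)<\varepsilon$, and let
$$
S(u,t,w)=(\lambda u,\lambda t,w).
$$
This is a diffeomorphism of $\zeta$ which preserves $\zeta_2$. The embedding
$S\circ g\circ S^{-1}$ is defined on $\zeta_2\supset U$ and moves each point by
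less than $2\varepsilon$. By $(*)$ it is unobstructed on a neighborhood of the zero
section. By~\eqref{eq_G},
$$
(\id\times H)\circ I=J\circ S^{-1}\circ(S\circ g\circ S^{-1})\circ S\circ K .
$$
Claim~\ref{claim_K} and (S1) show that this map is unobstructed on a neighborhood
of the zero section of $\xi$.

Therefore $\id\times H$ is unobstructed on a neighborhood of the diagonal of
$Y\times Y$. By~\eqref{eq_natural}, the class $\pr_2^*\kappa(H)$ vanishes on this
neighborhood. Pulling back by the diagonal map gives $\kappa(H)=0$, which proves
Proposition~\ref{prop_unobstructed}. \qed

\section{Proofs of the lemmas}\label{sec_lemmas}

\subsection{Proof of Lemma~\ref{lem_radial}}\label{sec_radial}
We begin with the boundary map.

\begin{claim}\label{claim_qi}
There is $L\ge1$ such that every $q_e$ is a quasi-isometry satisfying
$$
L^{-1}d(v,v')-L\le d(q_e(v),q_e(v'))\le L\,d(v,v').
$$
\end{claim}
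\begin{proof}
The upper bound holds because $q$ is smooth and $E$ is compact. For fixed $b$, the
map $q|_{M_b}$ is a homotopy equivalence of closed manifolds. So its lifts to the
universal covers are quasi-isometries, with constants independent of $e\in M_b$.
If $b'$ is close to $b$, a local trivialization identifies $M_{b'}$ with $M_b$ by
a $2$-bi-Lipschitz diffeomorphism. Under this identification $q|_{M_{b'}}$ and
$q|_{M_b}$ are joined by a homotopy whose tracks have length at most $1$. Hence
the constants are locally bounded on $B$, which is compact.
\end{proof}

The spaces $(T_xN,d)$ are all isometric to the universal cover of $N$, which is
Gromov hyperbolic. The Morse lemma~\cite[III.H.1.7]{BH} therefore gives one
constant $D$ such that, for every unit vector $\theta\in V_e$ and all
$0\le r\le R$, the point $q_e(r\theta)$ lies within distance $D$ of the segment
from $0$ to $q_e(R\theta)$. Let $R\to\infty$ along a sequence for which the
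directions of these segments converge. We obtain a unit vector
$\beta(\theta)\in T_{q(e)}N$ such that the whole curve $r\mapsto q_e(r\theta)$ lies
within distance $D$ of the ray spanned by $\beta(\theta)$. Put
$$
\ell_\theta(r)=|q_e(r\theta)|.
$$
This function is $L$-Lipschitz, $\ell_\theta(0)=0$, and
$\ell_\theta(r)\ge L^{-1}r-L$. If $d(q_e(r\theta),a\beta(\theta))\le D$ with
$a\ge0$, then $|a-\ell_\theta(r)|\le D$. Hence
\begin{equation}\label{eq_morse}
d\bigl(q_e(r\theta),\ \ell_\theta(r)\beta(\theta)\bigr)\le 2D .
\end{equation}

\begin{claim}\label{claim_beta}
The map $\beta$ is a fiberwise homeomorphism from the unit sphere bundle of $V$ to
that of $q^*TN$.
\end{claim}
\begin{proof}
By~\eqref{eq_log} and~\eqref{eq_morse}, for $r>L^2$,
$$
\left|\frac{q_e(r\theta)}{|q_e(r\theta)|}-\beta(\theta)\right|
\le\frac{2D}{L^{-1}r-L}.
$$
So $\beta$ is independent of the choices made, and it is a uniform limit of
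continuous maps.

Distinct rays from the origin diverge, by~\eqref{eq_log}. Hence the unit spheres
of $V_e$ and $T_{q(e)}N$ are the Gromov boundaries of these spaces, and $\beta$
restricts to the boundary map of the quasi-isometry $q_e$. This map is
bijective~\cite[III.H.3.9]{BH}. Thus $\beta$ is a continuous bijection of compact
Hausdorff spaces.
\end{proof}

The function $\ell_\theta$ need not be monotone, so we average it. Let
$T=L(L+4D+1)$. By~\eqref{eq_morse} and Claim~\ref{claim_qi},
$$
|\ell_\theta(r+T)-\ell_\theta(r)|
\ge d\bigl(q_e((r+T)\theta),q_e(r\theta)\bigr)-4D\ge 1
\qquad\text{for all } r\ge0 .
$$
The difference $\ell_\theta(r+T)-\ell_\theta(r)$ is continuous in $r$ and
nonnegative at $r=0$. So it is at least $1$ for all $r$. Define
$$
\phi_\theta(r)=\frac1T\int_0^T\bigl(\ell_\theta(r+s)-\ell_\theta(s)\bigr)\,ds .
$$
This function is continuous in $(\theta,r)$ and satisfies
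$$
\phi_\theta(0)=0,\qquad
\phi_\theta'(r)=\frac{\ell_\theta(r+T)-\ell_\theta(r)}T\in\Bigl[\frac1T,L\Bigr],
\qquad |\phi_\theta(r)-\ell_\theta(r)|\le LT .
$$
In particular $\phi_\theta$ is a homeomorphism of $[0,\infty)$. Set
$$
k_e(r\theta)=\phi_\theta(r)\,\beta(\theta).
$$
Then $k\colon V\to q^*TN$ is a fiberwise bijection. It is continuous away from the
zero section, and it is continuous along the zero section because
$|k_e(v)|\le L|v|$. By invariance of domain it is a homeomorphism.
By~\eqref{eq_morse}, the first assertion of the lemma holds with $C_0=2D+LT$.

It remains to deform $k$ to a linear map. Replacing $\phi_\theta(r)$ by
$(1-s)\phi_\theta(r)+sr$ gives a fiberwise isotopy from $k$ to the cone
$r\theta\mapsto r\beta(\theta)$. Let $\mathcal H\to E$ be the bundle whose fiber
over $e$ is the space of homeomorphisms from the unit sphere of $V_e$ to the unit
sphere of $T_{q(e)}N$. Let $\mathcal O\subset\mathcal H$ be the subbundle of linear
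isometries. By Claim~\ref{claim_beta}, $\beta$ is a section of $\mathcal H$.

Both vector bundles have rank four, so on each fiber the inclusion
$\mathcal O\subset\mathcal H$ is the inclusion $O(4)\subset\Top(\Sp^3)$. By the
Smale conjecture this is a weak homotopy equivalence. Since $E$ is a finite
complex, $\beta$ is homotopic through sections to a section of $\mathcal O$, which
we may take to be smooth. The cone on this homotopy is a fiberwise isotopy from the
cone on $\beta$ to a smooth isomorphism $V\to q^*TN$. This proves the second
assertion. \qed

\subsection{Proof of Lemma~\ref{lem_block}}
Triangulate $B$ by simplices of diameter less than $\delta$. For a closed simplex
$\sigma$ put
$$
Y_\sigma=p^{-1}(\sigma)\times\Sp^1,\qquad Z_\sigma=N\times\Sp^1\times\sigma .
$$
These are compact manifolds of dimension $5+\dim\sigma$, and their boundaries are
the parts over $\partial\sigma$. Call a map $Y\to Z$ a \emph{block map} if it sends
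each $Y_\sigma$ into $Z_\sigma$. The map $F$ is a block map, and it restricts to a
homotopy equivalence $Y_\sigma\to Z_\sigma$ for every $\sigma$.

We argue by induction on $j\ge0$. Suppose that $F$ has been deformed through block
maps to a map which restricts to a homeomorphism $Y_\tau\to Z_\tau$ whenever
$\dim\tau<j$. Over a $j$-simplex $\sigma$ this map is a homotopy equivalence which
is a homeomorphism of the boundaries. The manifold $N\times\Sp^1$ is nonpositively
curved and has dimension five. So topological rigidity deforms the map
$Y_\sigma\to Z_\sigma$, relative to the boundary, to a homeomorphism. Do this for
all $j$-simplices. Then extend the deformation over the remaining simplices
$\sigma'$ in order of increasing dimension, using the homotopy extension property
of $(Y_{\sigma'},\partial Y_{\sigma'})$. This completes the inductive step.

In the end we obtain a homotopy through block maps from $F$ to a map $H$ which is
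a homeomorphism over every simplex. Hence $H$ is a homeomorphism. The projection
to $B$ of each track lies in one simplex, so the homotopy is a
$\delta$-homotopy. \qed

\section{Final remarks}

\subsection{Other dimensions}
Apart from the dimension bounds needed in Section~\ref{sec_background}, we used
that the fibers have dimension four only in the last paragraph of
Section~\ref{sec_radial}. So the proof also gives a criterion in dimensions
$n\ge5$. A homotopy equivalence $f\colon M\to N$ of negatively curved
$n$-manifolds is homotopic to a diffeomorphism provided that its boundary map
$\beta$ is isotopic, through fiberwise homeomorphisms, to a linear map. For the
examples of~\cite{FJ89, On, FJO} there can be no such isotopy.

\begin{question}
Is the boundary map $\beta$ fiberwise isotopic to a linear map when $n=5$?
\end{question}

A positive answer would solve Problem~\ref{prob} in dimension five.

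\subsection{What remains in dimension four}
Theorem~\ref{thm_main} reduces the case $n=4$ of Problem~\ref{prob} to the
following question.

\begin{question}
Is every smooth $s$-cobordism between two negatively curved $4$-manifolds a smooth
product?
\end{question}

Our argument does not show that such a cobordism is even a topological product.
It also needs the fundamental group to be hyperbolic, because for general CAT(0)
spaces a quasi-isometry need not induce a homeomorphism of the
boundaries~\cite{CK}. We do not know whether Theorem~\ref{thm_main} holds for all
nonpositively curved $4$-manifolds.

\end{document}
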